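\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{problem}{Problem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\bz}{\mathbf z}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}
\title[Primes and H\"older skew products]{A prime number theorem for H\"older skew products over affine linear flows}
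\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every orbit of an ergodic H\"older continuous extension of a zero entropy affine linear flow on a torus by a compact connected Lie group is equidistributed along the primes. The H\"older exponent is arbitrary and there is no Diophantine condition. The proof rests on an estimate for bilinear sums of unitary cocycles, obtained by passing to short arithmetic progressions at several scales. We also show that the conclusion can fail for the modulus of continuity $1/\log(1/r)$. As an application, the prime number theorem holds for every uniquely ergodic H\"older skew product on $\T^2$. Kanigowski, Lema\'nczyk and Radziwi{\l}{\l} proved this for analytic cocycles of zero mean and left open even the $C^\infty$ case.
\end{abstract}
\maketitle

\section{Introduction}

Let $\pi(N)$ be the number of primes $p\le N$ and let $\mu$ be the M\"obius function. Sums of a sequence over the primes are traditionally studied together with its sums against $\mu$. For sequences $f(T^nx)$ realized in a flow $(X,T)$ of zero topological entropy, Sarnak \cite{Sar} conjectured that the sums against $\mu$ always cancel. The question about primes is harder, and has no such conjectural answer. We say that a flow with an invariant probability measure $m$ \emph{satisfies the prime number theorem} if
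\begin{equation}\label{pnt}
\lim_{N\to\infty}\frac1{\pi(N)}\sum_{p\le N}f(T^px)=\int_X f\,dm
\qquad\text{for all } f\in C(X),\ x\in X.
\end{equation}
This holds for irrational rotations by Vinogradov's theorem and for totally ergodic nilsystems by work of Green and Tao \cite{GT}. See \cite{Bou,MR,Mul} for symbolic systems and \cite{Kan} for some smooth flows.

Our motivation comes from the simplest non-algebraic flows, the skew products
\begin{equation}\label{anzai}
T_{\alpha,\psi}(x,y)=(x+\alpha,\,y+\psi(x))
\end{equation}
on $\T^2$. Their M\"obius disjointness was proved under successively weaker smoothness assumptions in \cite{LS,Wang,HWY,KLR1,Fav}, the last of which treats $\psi\in C^{1+\varepsilon}$. Wei \cite{Wei} used estimates in short arithmetic progressions to study products of rigid systems with affine linear flows. She also obtained logarithmic M\"obius disjointness for products of such flows with \eqref{anzai} when $\psi$ is Lipschitz. The arithmetic input behind the low regularity results depends on the small prime factors of typical integers, and says nothing about primes.

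Kanigowski, Lema\'nczyk and Radziwi{\l}{\l} \cite{KLR2} proved \eqref{pnt} for uniquely ergodic $T_{\alpha,\psi}$ when $\psi$ is real analytic with zero mean, and showed that it can fail for continuous $\psi$. They asked whether it holds for $\psi\in C^\infty$, and what the optimal smoothness exponent is, even conjecturally. Our first main result shows that every positive exponent suffices, in a much larger class of flows.

\begin{theorem}\label{main}
Let $S$ be an affine linear transformation of $\T^d$ of zero topological entropy, $G$ a compact connected Lie group, and $\psi:\T^d\to G$ a H\"older continuous map. Put
\[T(y,g)=(Sy,\psi(y)g).\]
Then $T$ satisfies the prime number theorem with respect to Haar measure if and only if it is ergodic for this measure. In that case the convergence in \eqref{pnt} is uniform in $x$.
\end{theorem}

Our second main result is the bilinear estimate behind Theorem \ref{main}. Let $U$ be a H\"older map from $\T^d$ to a unitary group. Define $U_h$ for $h\in\Z$ by $U_1=U$ and $U_{t+h}(y)=U_h(S^ty)U_t(y)$. The \emph{spectral measure} of $U$ is the probability measure $\sigma$ on $\T$ with
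\[\widehat\sigma(h):=\int_\T e(h\omega)\,d\sigma(\omega)=\int_{\T^d}\tr U_h(y)\,dy,\]
where $\tr$ is the normalized trace.

\begin{theorem}\label{bil}
Let $S$ be an ergodic affine linear transformation of $\T^d$ of zero entropy. Let $U$ be as above, and suppose that $\sigma$ has no rational atom. Fix $\varepsilon>0$, and let $N=5ML$ with $M\ge N^\varepsilon$ and $L\ge MN^\varepsilon$. Let $|\alpha_m|,|\beta_n|\le1$, where $\alpha$ is supported on the primes in $(M,2M]$ and $\beta$ on the integers in $(L,2L]$ with no prime factor $\le2M$. Then
\[\sum_{mn\le N'}\alpha_m\beta_nU_{mn}(y)=o\Big(\frac N{\log^2N}\Big)\qquad(N\to\infty),\]
uniformly in $M,L,N',\alpha,\beta$ and $y\in\T^d$.
\end{theorem}

For comparison, it is explained in \cite{KLR2} that bilinear information for \eqref{anzai} seemed to be available only when one variable is at most $N^{o(1)}$. That paper instead approximates the orbit by periodic sequences times polynomial phases, and uses results on primes in short intervals. Theorem \ref{bil} allows $M$ to be almost as large as $N^{1/2}$, and we use no information about zeros of $L$-functions.

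Here is the idea of the proof. The Cauchy--Schwarz inequality over short intervals replaces $U_t$ by $\tr U_h(S^ty)$, a function on the base, and leads to the equation $mn'-m'n=h$. We regard a solution as an edge joining the primitive vectors $(m,n)$ and $(m',n')$. Counting $4$-cycles in this graph disposes of the non-resonant Fourier modes. Over a Liouville base the resonant modes remain, and they may carry local frequencies that vary too roughly to be analyzed. We do not try to determine these frequencies. We average along a short progression twisted by them, and start again at an exponentially smaller scale. After at most $d+1$ such steps the frequency must be an atom of $\sigma$, and an average over sublattices shows that it cannot be irrational.

Several ingredients are borrowed. Graphs on primitive vectors with small determinant come from the work on shifted primes in \cite{OAI}; see also \cite{Lic,Hug}. We use none of the results of those papers. The factorization of the base orbit and the passage to short progressions are modelled on \cite{GT2,Wei}. Sieve weights are removed by a version of the densification of Conlon, Fox and Zhao \cite{CFZ}. The weights themselves are those of the enveloping sieve \cite{GT3}, and the moment computation in Section \ref{secmain} follows Montgomery and Vaughan \cite{MV}.

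We do not treat nilmanifold bases or towers of several extensions, and we obtain no rate. The following question also remains.

\begin{problem}
For which moduli of continuity of $\psi$ does Theorem \ref{main} hold?
\end{problem}

A quantitative counterpart of the continuous counterexample in \cite{KLR2} limits the possible answers.

\begin{theorem}\label{counter}
There is a uniquely ergodic $T_{\alpha,\psi}$ with $|\psi(x+r)-\psi(x)|\ll1/\log(1/r)$ for $0<r\le1/2$, for which the limit in \eqref{pnt} fails to exist for some $f$ and some point.
\end{theorem}

By \cite{Fur}, $T_{\alpha,\psi}$ is uniquely ergodic when $\alpha$ is irrational and $\psi$ is Lipschitz of non-zero degree. Hence Theorem \ref{main} contains the following.

\begin{corollary}
If $\psi:\T\to\T$ is H\"older continuous and $T_{\alpha,\psi}$ is uniquely ergodic, then $T_{\alpha,\psi}$ satisfies the prime number theorem. So does every ergodic product of $T_{\alpha,\psi}$ with a zero entropy affine linear flow on a torus. In particular, \eqref{pnt} holds for $T_{\alpha,\psi}$ whenever $\alpha$ is irrational and $\psi$ is Lipschitz of non-zero degree.
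\end{corollary}

\textbf{Notation.} We write $e(x)=e^{2\pi ix}$, $[H]=\{1,\dots,H\}$, and $\E$ for an average. The distance from a real $x$ to $\Z$ is $\|x\|$, and matrices have the norm $|B|=(\tr BB^*)^{1/2}$. The Fej\'er weights are
\[F_H(h)=\frac1H\Big(1-\frac{|h|}H\Big)_+,\qquad \widehat F_H(\xi)=\sum_hF_H(h)e(h\xi)=|\E_{j\in[H]}e(j\xi)|^2.\]
They form a probability distribution which gives each residue class modulo $r$ mass at most $1/r+1/H$. The letter $C$ denotes an absolute constant, and $\fS(n)=(|n|/\varphi(|n|))^C$; in both, $C$ may change from line to line. Other implied constants may depend on $S,U,\varepsilon$. Finally, $\tau_3$ is the ternary divisor function.

\section{A factorization theorem at several scales}\label{secfac}

Theorem \ref{bil} is proved by contradiction. In Sections \ref{secfac}, \ref{secbil} and the appendix we therefore work along a sequence $N\to\infty$, on which we fix a non-principal ultrafilter. Everything except $S,U,\varepsilon$ may depend on $N$, and all assertions and asymptotic notation are understood along the ultrafilter. Thus each quantity is either bounded or tends to infinity. An estimate proved for every choice of parameters in a given range is uniform, as one sees by making the worst choice for each $N$. We write $\cL$ for any quantity of size $(\log N)^{O(1)}$.

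Let $Sy=Ay+y_*$ be ergodic of zero entropy. The eigenvalues of $A$ are roots of unity. If one had order $n>1$, a non-zero $\kappa\in\Z^d$ annihilated by the $n$-th cyclotomic polynomial of $A$ would give a non-constant invariant function $\sum_{0\le j<n}e(\kappa\cdot S^jy)$. So $A$ is unipotent. After lifting to $\R^d$, the orbit of a point $y_0$ is
\[y_t=S^ty_0=\sum_{j=0}^dc_jt^j.\]
Let $\kappa\ne0$, and let $j$ be least with $\kappa(A-I)^j=0$. The leading coefficient of $\kappa\cdot y_t$ is $\kappa(A-I)^{j-1}y_*/j!$. It does not depend on $y_0$, and it is irrational by ergodicity. In particular $S$ is uniquely ergodic and totally ergodic.

\begin{definition}
Let $Z\le\log N$ tend to infinity. A real number $\lambda$ is \emph{$(Z,j)$-major} if $\|r\lambda\|\le\cL N^{-j}$ for some integer $1\le r\le Z^{O(1)}$. A vector $\kappa\in\Z^d$ is \emph{$Z$-resonant} if $|\kappa|\le Z^{O(1)}$ and $\kappa\cdot c_j$ is $(Z,j)$-major for $1\le j\le d$.
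\end{definition}

The $(Z,j)$-major numbers are closed under addition and under multiplication by rationals of height $Z^{O(1)}$.

\begin{theorem}\label{fac}
There are an integer $0\le s\le d$, $A$-invariant subtori $Y_0\subseteq\dots\subseteq Y_s=\T^d$, integers $1=q_s\mid q_{s-1}\mid\dots\mid q_0$, and numbers $Z_0,\dots,Z_s$ and $D_0,\dots,D_{s-1}$ tending to infinity, with
\[Z_0=\log N,\qquad D_i\le Z_i^{O(1)},\qquad Z_{i+1}=\log D_i,\qquad q_i\le D_i^2\qquad(i<s),\]
such that the following hold for $0\le i\le s$.

(i) The lattice $Y_i^\perp\subseteq\Z^d$ has a basis of size $Z_i^{O(1)}$ and contains every $Z_i$-resonant vector.

(ii) If $|t|,|t'|\le2N$ and $t\equiv t'\pmod{q_i}$, then $\dist(y_t-y_{t'},Y_i)\le\cL|t-t'|/N$.
\end{theorem}

\begin{proof}
Given $Z_i$, let $V_i$ be the real span of a maximal linearly independent family of $Z_i$-resonant vectors, and define $Y_i$ by $Y_i^\perp=V_i\cap\Z^d$. Then (i) holds. By Cramer's rule, every vector of $Y_i^\perp$ of size $Z_i^{O(1)}$ is resonant. If $\kappa$ is resonant then so is $\kappa A$, since $\kappa A\cdot y_t=\kappa\cdot y_{t+1}-\kappa\cdot y_*$. Hence $Y_i$ is invariant. If $V_i=0$, put $s=i$ and stop.

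Otherwise take a basis of $Y_i^\perp$ whose largest norm is least possible. For each basis vector $\kappa$ and each $j\ge1$, there is a unique rational of denominator at most $\cL$ within $\cL N^{-j}$ of $\kappa\cdot c_j$. Let $q_i'$ be the least common denominator of these rationals, and let $D_i$ be the sum of $q_i'$ and the largest norm in the basis. Then $D_i\le Z_i^{O(1)}$, and (ii) holds for every multiple of $q_i'$. The irrationality of the leading coefficients shows that $D_i\to\infty$.

Put $Z_{i+1}=\log D_i$. Clearly $V_{i+1}\subseteq V_i$, and equality would give $D_i\le(\log D_i)^{O(1)}$. So the process stops with $s\le d$. Take $q_i=q_i'\cdots q_{s-1}'$.
\end{proof}

We shall also use the following facts. They are \cite[Proposition 4.3, Lemma 4.5]{GT2} combined with \cite[Lemma 3.2]{GT}; see also \cite[Section 2]{Wei}. The case $j=0$ of (ii) follows from the other cases by the triangle inequality.

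\begin{lemma}\label{weyl}
Let $g(l)=\sum_jg_jl^j$ be a real polynomial of bounded degree, and let $0<\delta<1/2$.

(i) If $|\E_{l\in[P]}e(g(l))|\ge\delta$, then there is $1\le r\le\delta^{-O(1)}$ with $\|rg_j\|\le\delta^{-O(1)}P^{-j}$ for $j\ge1$.

(ii) If $\|g(l)\|\le\rho\le\delta/4$ for at least $\delta P$ values $l\in[P]$, then there is $1\le r\le\delta^{-O(1)}$ with $\|rg_j\|\le\rho\,\delta^{-O(1)}P^{-j}$ for $j\ge0$.
\end{lemma}

\section{Proof of Theorem \ref{bil}}\label{secbil}

Suppose that the theorem is false. Then there are counterexamples with
\begin{equation}\label{false}
\Big|\frac1N\sum_{t\le N'}v_0(t)U_t(y_0)\Big|\gg1,\qquad v_0(t)=\log^2N\sum_{mn=t}\alpha_m\beta_n.
\end{equation}
Apply Theorem \ref{fac} to the orbit of $y_0$. The atoms of $\sigma$ are irrational and countable in number. We can therefore let $D_s\le Z_s$ tend to infinity so slowly that
\begin{equation}\label{slow}
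Z_s\min_{1\le n\le D_s^6}\|n\omega\|\to\infty\qquad\text{for each atom }\omega.
\end{equation}
Put $Z_{s+1}=\log D_s$, $q_{s+1}=1$ and $Y_{-1}=\{0\}$. With $C_0$ a large absolute constant, set
\[R_i=\lceil(Z_iD_i)^{C_0}\rceil,\quad H_i=q_iR_i\quad(0\le i\le s),\qquad H_{s+1}=\lceil Z_{s+1}^{C_0}\rceil.\]
We often use that a quantity of size $Z_{i+1}^{O(1)}$ is less than $D_i$.

\subsection{Splitting into major and minor arcs}
For $-1\le i\le s$ define
\[\Gamma_h^{(i)}(y)=\int_{Y_i}\tr U_h(y+y')\,dy'.\]
At scale $i$, we regard $\Gamma^{(i)}$ as the major arc part of $\Gamma^{(i-1)}$ and the difference as the minor arc part. If $\gamma\le1$ is the H\"older exponent of $U$, unipotence gives
\begin{equation}\label{holder}
|U_h(y)-U_h(y')|\ll|h|^{d+1}\dist(y,y')^\gamma.
\end{equation}

Cover $(0,N]$ by consecutive \emph{windows} $I=(x_I,x_I+X]$, where $q_0\mid X\mid x_I$ and $N/X$ is comparable to a large fixed power of $\log N$. By \eqref{holder} and Theorem \ref{fac}(ii), the power can be chosen so that
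\begin{equation}\label{freeze}
|\Gamma^{(i)}_h(y_t)-\Gamma^{(i)}_h(y_{t'})|\le(\log N)^{-10}
\end{equation}
whenever $i\ge0$, $|h|\le H_0$, $t\equiv t'\pmod{q_i}$, $|t-t'|\le2X$ and $|t|,|t'|\le 2N$. A function of $t$ is \emph{$q$-coarse} if it depends only on the window of $t$ and on $t\bmod q$. All sequences $v$ and all shifts below are bounded by $\cL$, so effects at the ends of windows are negligible.

For a kernel $\Pi(t,h)$ put
\[\langle v,\Pi\rangle=\frac1N\sum_{t,h}v(t+h)\overline{v(t)}\,\Pi(t,h).\]
Let $f_i(t)$ be the unit vector $y'\mapsto U_t(y_0+y')$ in the space of matrix-valued $L^2$ functions on $Y_i$. Since $Y_i$ is invariant, the inner product of $f_i(t+h)$ with $f_i(t)$ is $\Gamma_h^{(i)}(y_t)$. Thus
\begin{equation}\label{Q}
\cQ_{i,H}(v):=\langle v,F_H(h)\Gamma_h^{(i)}(y_t)\rangle=\frac1N\sum_x\big\|\E_{l\in[H]}v(x+l)f_i(x+l)\big\|^2.
\end{equation}

We call $v$ \emph{admissible at scale $i$} if $v\ll\log^2N$, if $v$ is supported on integers coprime to $q_i$ within $\cL$ of $(ML,4ML]$, and if in every window
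\begin{equation}\label{adm}
\E_{t\in I}|v(t)|^2\ll Z_i^4,\qquad \E_{t\in I}|v(t+h)v(t)|\ll\frac{|h|}{\varphi(|h|)}\quad(0<|h|\le Z_i^{O(1)}).
\end{equation}
The sequence $v_0$ is admissible at scale $0$. Only the last bound needs comment. If $mn'-m'n=h$ with $0<|h|\le\cL$, then $m\ne m'$. For fixed $m,m'$, the solutions with $m'n\in I$ are $(n,n')=(n_0+lm,n_0'+lm')$, with $l$ in an interval of length $X/(mm')\ge N^{\varepsilon/2}$. By the upper bound sieve \cite{FI}, the number with $\beta_n\beta_{n'}\ne0$ is
\[\ll\frac X{mm'\log^2N}\,\frac{|h|}{\varphi(|h|)}.\]
Summing over the primes $m,m'$ gives the bound.

The theorem follows from three propositions.

\begin{proposition}\label{major}
Let $0\le i\le s$. Suppose that $v_i$ is admissible at scale $i$ and $\cQ_{i,H_i}(v_i)\gg1$. Then there are an integer $Q_i\le D_i^5$ divisible by $q_i$ and by all primes up to $Z_{i+1}$, an integer $J_i\in[R_i^{1/3},R_i^{1/2}]$, and a real function $\theta_i$ constant on windows, such that
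\[v_{i+1}(t)=\E_{j\in[J_i]}v_i(t+Q_ij)e(j\theta_i(t))\]
has the following properties.

(i) It is admissible at scale $i+1$, and $\cQ_{i,H_{i+1}}(v_{i+1})\gg1$.

(ii) Let $\Pi$ be $q_i$-coarse in $t$ and supported on $0<|h|\le Z_{i+1}^{O(1)}$, with $\sum_h\sup_t|\Pi(t,h)|\ll1$. Then $\langle v_{i+1},\Pi\rangle=\langle v_i,\mathcal E_i\Pi\rangle+o(1)$, where
\[\mathcal E_i\Pi(t,l)=\sum_{j,h:\ (1+Q_ij)h=l}F_{J_i}(j)\,\Pi(t,h)\,e(jh\theta_i(t)).\]

(iii) If $i=s$, then $\theta_s=Q_s\omega$ for a fixed atom $\omega$ of $\sigma$.
\end{proposition}

\begin{proposition}\label{minor}
If $0\le i\le s$ and $v_i$ is obtained from $v_0$ by $i$ applications of Proposition \ref{major}, then $\cQ_{i-1,H_i}(v_i)=\cQ_{i,H_i}(v_i)+o(1)$.
\end{proposition}

\begin{proposition}\label{last}
If $v_{s+1}$ is obtained from $v_0$ by $s+1$ applications of Proposition \ref{major}, then $\cQ_{s,H_{s+1}}(v_{s+1})=o(1)$.
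\end{proposition}

\begin{proof}[Proof of Theorem \ref{bil}, assuming Propositions \ref{major}--\ref{last}]
By \eqref{false}, \eqref{Q} and Cauchy--Schwarz, $\cQ_{-1,H_0}(v_0)\gg1$. Applying Propositions \ref{minor} and \ref{major} alternately, we reach $\cQ_{s,H_{s+1}}(v_{s+1})\gg1$. This contradicts Proposition \ref{last}.
\end{proof}

\subsection{The major arc estimate}

\begin{proof}[Proof of Proposition \ref{major}]
We drop the index $i$, and write $Z'=Z_{i+1}$ and $v'=v_{i+1}$.

\emph{Step 1: a frequency in each window.} For $a\in\Z$ put
\begin{align*}
\widehat v_{I,a}(\xi)&=(q/X)^{1/2}\sum_n(v1_I)(x_I+qn+a)e(-n\xi),\\
\phi_{I,a}(\xi)&=\E_{0\le j<R}f(x_I+qj+a)e(j\xi).
\end{align*}
In \eqref{Q} with $H=qR$, rounding $x$ down to a multiple of $q$ costs $O(Z^4/R)$. For such $x\in I$, \eqref{freeze} allows us to replace $f(x+l)$ by $f(x_I+l)$. Plancherel's theorem then gives
\begin{equation}\label{planch}
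\cQ_{i,H}(v)=\E_I\int_\T c_I(\xi)\,d\xi+o(1),\qquad c_I=\big\|\E_{a\in[q]}\widehat v_{I,a}\phi_{I,a}\big\|^2.
\end{equation}
Since $v$ is supported on integers coprime to $q$, we have $c_I\le\frac{\varphi(q)}qP_I\fm_I$, where
\[P_I=\E_{a\in[q],\,(a,q)=1}\|\phi_{I,a}\|^2,\qquad\fm_I=\E_{a\in[q]}|\widehat v_{I,a}|^2.\]
By \eqref{adm}, the Fourier coefficients of $\fm_I$ satisfy
\begin{equation}\label{mhat}
\widehat\fm_I(0)\ll Z^4,\qquad|\widehat\fm_I(j)|\ll\frac{q|j|}{\varphi(q|j|)}\quad(0<|j|\le Z^{O(1)}).
\end{equation}
Divide $\T$ into $2R$ equal arcs $\mathfrak a$. The large sieve gives $\sum_{\mathfrak a}\max_{\mathfrak a}P_I\ll1$. Also $\int_{\mathfrak a}\fm_I\ll\fm_I*\widehat F_R$ throughout $\mathfrak a$, so
\[\sum_{\mathfrak a}\Big(\int_{\mathfrak a}\fm_I\Big)^2\ll\frac1R\sum_{|j|<R}|\widehat\fm_I(j)|^2\ll\Big(\frac q{\varphi(q)}\Big)^2.\]
By Cauchy--Schwarz, the arcs with $\max_{\mathfrak a}P_I<\eta$ contribute $O(\eta^{1/2})$ to \eqref{planch}. There are $O(1/\eta)$ other arcs. Fix $\eta$ small, and in each window take the one of these with the largest contribution, if there is one. We obtain points $\xi_I$ with
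\begin{equation}\label{arc}
\E_I\int_{\|\xi-\xi_I\|\le O(1/R)}c_I(\xi)\,d\xi\gg1.
\end{equation}
If $i=s$, then $q=1$ and $P_I(\xi)=\int\widehat F_R(\xi+\omega)\,d\sigma(\omega)$. This is at least $\eta$ only within $O(1/R)$ of the negatives of finitely many fixed atoms. By the pigeonhole principle we may then take $\xi_I=-\omega$ for all $I$.

\emph{Step 2: a stable modulus.} Let $\fm$ be the measure with density $\E_I\fm_I(\xi+\xi_I)$, and put $E(b,r)=\{\xi:\|b\xi\|\le r\}$. Majorizing by a Fej\'er kernel and using \eqref{mhat}, we get
\begin{equation}\label{mass}
\fm(E(b,r))\ll\log Z'+Z^4r\qquad(1\le b\le D^4,\ R^{-1/2}\le r\le1).
\end{equation}
Let $B=\exp(\sqrt{Z'})$. Start with $b=\prod_{p\le Z'}p\le D^2$ and $r=R^{-1/2}$. If some integer $1\le h\le B$ satisfies
\[\fm(E(bh,B^4r))>\fm(E(b,r))+1/\log Z',\]
replace $(b,r)$ by $(bh,B^4r)$ and repeat. Since $B^{O(\log^2Z')}\le D$, \eqref{mass} shows that this stops after $O(\log^2Z')$ steps, with $b\le D^3$ and $r\le DR^{-1/2}$. Put $J=\lfloor1/(B^2r)\rfloor$. We claim that
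\begin{equation}\label{stable}
\int\big|\widehat F_J(bh\xi)-1_{E(b,r)}(\xi)\big|\,d\fm(\xi)=o(1)\qquad(1\le|h|\le B).
\end{equation}
On $E(b,r)$ the integrand is $O(B^{-2})$. The set $E(b|h|,B^4r)\setminus E(b,r)$ has measure at most $1/\log Z'$. Elsewhere $\widehat F_J(bh\xi)\le(J\|bh\xi\|)^{-2}$, and a dyadic decomposition with \eqref{mass} gives $O(B^{-4}\log Z'+Z^4/J)$. This proves \eqref{stable}.

\emph{Step 3: conclusion.} Set $Q=qb$, and $\theta=-b\xi_I$ on $I$. Then (iii) holds. Passing from $v$ to $v'$ multiplies the integrand in \eqref{planch} by $\widehat F_J(b(\xi-\xi_I))$. This is $1+o(1)$ on the range of \eqref{arc}, because $bJ=o(R)$. So $\cQ_{i,H}(v')\gg1$. Inserting an inner average of length $H_{i+1}$ in \eqref{Q} and using the triangle inequality gives
\[\cQ_{i,H}(v')^{1/2}\le\cQ_{i,H_{i+1}}(v')^{1/2}+O(Z^2H_{i+1}/H),\]
so $\cQ_{i,H_{i+1}}(v')\gg1$.

The size and support conditions on $v'$ are clear, since $q_{i+1}\mid q\mid Q$. For $|h|\le Z'^{O(1)}$ we have
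\[\E_{t\in I}|v'(t+h)v'(t)|\le\sum_jF_J(j)\E_{t\in I}|v(t+h+Qj)v(t)|+o(1)\ll\frac{(h,Q)}{\varphi((h,Q))}.\]
Here a term with $h+Qj=0$ contributes $O(Z^4/J)$. For the other terms we used \eqref{adm}, the distribution of $F_J$ in residue classes, and
\[\frac n{\varphi(n)}\ll\frac{(n,Q)}{\varphi((n,Q))}\sum_{l\mid n,\ (l,Q)=1}\frac1l.\]
As $Q/\varphi(Q)\ll Z'$, this proves (i).

For (ii), fix $h$ and a $1$-bounded $q$-coarse function $g$. For $|b'|\le\cL$, the expression
\[\sum_jF_J(j)\,\E_I\E_{t\in I}\,v(t+h+qb'j)\overline{v(t)}\,e(-b'j\xi_I)g(t)\]
equals, up to $o(1)$,
\[\E_I\int\widehat F_J(b'(\xi-\xi_I))\,\E_{a\in[q]}\,g(x_I+a)\widehat v_{I,a+h}(\xi)\overline{\widehat v_{I,a}(\xi)}\,d\xi.\]
The average over $a$ is at most $\fm_I(\xi)$ in modulus. By \eqref{stable}, the choices $b'=b$ and $b'=bh$ give the same value up to $o(1)$. The first gives $N^{-1}\sum_tv'(t+h)\overline{v'(t)}g(t)+o(1)$, and the second gives the corresponding term of $\langle v,\mathcal E_i\Pi\rangle$. Summing over $h$ proves (ii).
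\end{proof}

\subsection{The determinant graph}
We first construct sieve weights. Put $\zeta_p(n)=\frac p{p-1}1_{p\nmid n}-1$, and $\zeta_r=\prod_{p\mid r}\zeta_p$ for square-free $r$.

\begin{lemma}\label{selberg}
Let $\mathcal P$ be a set of primes up to $z$, let $R\ge z\ge2$, and put $V=\prod_{p\in\mathcal P}(1-1/p)$. With $r$ running over square-free products of primes in $\mathcal P$, define
\[\mathcal G=\sum_{r\le R}\frac1{\varphi(r)},\qquad\lambda=\frac1{\mathcal G}\Big(\sum_{r\le R}\zeta_r\Big)^2.\]

(i) We have $\lambda=\sum_{r\le R^2}c_r\zeta_r$, with $c_1=1$ and $|c_r|\le\tau_3(r)$.

(ii) If $n$ has $j$ prime factors in $\mathcal P$, then $0\le\lambda(n)\le4^j\mathcal G$. If $j=0$, then $\lambda(n)=\mathcal G$.

(iii) We have $0\le1-\mathcal GV\le(\log z+O(1))/\log R$, and also $1-\mathcal GV\ll(\log z/\log R)^2$.
\end{lemma}

\begin{proof}
Expand the square using $\zeta_p^2=\frac1{p-1}-\frac{p-2}{p-1}\zeta_p$. Each prime of $r$ comes from the first factor, the second, or both. The remaining common primes contribute at most $\mathcal G$, and exactly $\mathcal G$ when $r=1$. This gives (i). Part (ii) follows from $|\zeta_r(n)|=1/\varphi(r/(r,n))$. Finally, $\mathcal GV$ is the probability that $r\le R$ when each $p\in\mathcal P$ divides $r$ independently with probability $1/p$. Apply Markov's inequality to $\log r$ and to $\log^2r$.
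\end{proof}

Put $w_0=N^{\varepsilon/1000}$, $w_i=\exp(Z_i^2)$ for $1\le i\le s+1$, and $w_{s+2}=1$. Note that $w_{i+1}$ exceeds every fixed power of $D_i$ for $i\le s$. Let $\lambda_i$ be the weight of Lemma \ref{selberg} for the primes in $(w_{i+1},w_i]$, with $R=w_i^3$, and put $\nu_i=\lambda_i\cdots\lambda_{s+1}$. Our vertex set is
\[\cU=\{u=(m,n):M<m\le2M,\ L<n\le2L,\ \gcd(m,n)=1\}.\]
Write $\nu_i(u)=\nu_i(m)\nu_i(n)$. By Lemma \ref{selberg},
\begin{equation}\label{mom}
\sum_u\nu_i(u)\ll N,\qquad\sum_u\nu_i(u)^4\ll NZ_i^C,
\end{equation}
and $\nu_0(m,n)\gg\log^2N$ whenever $\alpha_m\beta_n\ne0$.

Let $0<|k|\le\cL$, and let $\Pi$ be supported on $0<|h|\le\Delta\le\cL$. With $\det(u,u')=mn'-m'n$, define
\[\cM(u,u')=1_{(m,m')=1}\,1_{k\mid\det(u,u')}\,\Pi\big(m'n,\det(u,u')/k\big),\]
\[\|\Pi\|_{k,i}=\frac1N\sup_{|g|,|g'|\le1}\Big|\sum_{u,u'\in\cU}\nu_i(u)\nu_i(u')g(u)g'(u')\cM(u,u')\Big|.\]
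In $v_0(t+h)\overline{v_0(t)}$, write $t+h=mn'$ and $t=m'n$. The coefficient is the product of $\alpha_m\overline{\beta_n}$, a function of $u$, and $\overline{\alpha_{m'}}\beta_{n'}$, a function of $u'$. Both vectors are primitive, and $m,m'$ are distinct primes. Therefore
\begin{equation}\label{regroup}
|\langle v_0,\Pi\rangle|\ll\|\Pi\|_{1,0}.
\end{equation}

We record some elementary properties of this graph. The solutions $u'$ of $\det(u,u')=h$ form a coset of $\Z u$, so
\begin{equation}\label{one}
\text{for given $u$ and $h$, at most one $u'\in\cU$ has $\det(u,u')=h$.}
\end{equation}
Also $m\det(u',u'')=m'\det(u,u'')-m''\det(u,u')$. Hence the determinant of two neighbours of $u$ is at most four times the larger of their determinants with $u$, in modulus.

A \emph{configuration} is a tuple of distinct points $u_a=(m_a,n_a)\in\cU$, $1\le a\le r$, where $2\le r\le4$, such that $(m_a,k)=1$ and $k\mid\det(u_a,u_b)$ for all $a,b$. Distinct points connected by edges of $\cM$ form a configuration. Put
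\[h_{ab}=\det(u_a,u_b)/k,\qquad t_{ab}=m_bn_a,\qquad\delta=\prod_{a<b}h_{ab}\ne0.\]
A configuration lies in a unique lattice $\{n\equiv\rho m\pmod k\}$. So $u_a=\mathsf gz_a$, where the $z_a$ are primitive and $\mathsf g$ is an integer matrix of determinant $k$ with primitive top row $x$. The $SL_2(\Z)$-orbit of $\bz=(z_a)$ is the \emph{type}. Once a representative of the type is fixed, $\mathsf g$ is unique. All the coprimality conditions, including primitivity of the $u_a$, then depend only on $x$.

We use representatives with $z_1=(1,0)$ and all entries $O(\max|h_{ab}|)$. Solving for the first coordinates of $z_2,z_3$ shows the following:
\begin{equation}\label{triples}
\parbox{0.84\textwidth}{there are at most $(h_{12},h_{13})$ types of triples with given $h_{12},h_{13},h_{23}$, and none unless $(h_{12},h_{13})\mid h_{23}$.}
\end{equation}
Let $\mathcal B(\bz)$ be the set of $(x,\xi)\in\R^2\times\R$ with $x\cdot z_a\in(M,2M]$ and $\xi\,x\cdot z_a\in(L,2L]$ for all $a$. Give it the measure $\frac6{\pi^2}dx\,d\xi$, and on it put $t_{ab}=\xi(x\cdot z_a)(x\cdot z_b)$. Its total measure satisfies
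\begin{equation}\label{volume}
\vol(\bz)\ll N/\max|h_{ab}|.
\end{equation}

The next proposition is proved in Appendix \ref{app}.

\begin{proposition}\label{count}
Fix a type with $|h_{ab}|\le\cL$ and weights $W_a\in\{\nu_0,\dots,\nu_{s+1}\}$. Let $\Psi$ be a $1$-bounded function of the $t_{ab}$ which is $q$-coarse in each variable, where $q\le\cL$. Let $\Sigma$ be the sum of $\Psi\prod_aW_a(u_a)$ over configurations of this type, subject to $(m_a,m_b)=1$ for any prescribed set of pairs. The following hold up to errors $O(N^{1-\varepsilon/5})$.

(i) $\Sigma\ll\fS(k\delta)\vol(\bz)$.

(ii) If $W_1$ is replaced by $\nu_i-\nu_{i+1}$, where $i\le s$ and $q\le w_{i+1}$, then
\[\Sigma\ll\fS(k\delta)\vol(\bz)\Big(\frac1{w_{i+1}}+\sum_{p\mid k\delta,\ p>w_{i+1}}\frac1p\Big).\]

(iii) If $q=1$, there is a number $\mathfrak s(\bz)\ll\fS(\delta)$, independent of $k$ and $\Psi$, with
\[\Sigma=\Big(\mathfrak s(\bz)+O\Big(\fS(k\delta)\sum_{p\mid k}\frac1p\Big)\Big)\int_{\mathcal B(\bz)}\Psi.\]

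(iv) The number of tuples in $\cU^r$ that are $SL_2(\Z)$-equivalent to $\bz$ is $\vol(\bz)$.
\end{proposition}

There are only $\cL$ relevant types, so the errors can be ignored. By (iv) and \eqref{one}, for any pair $a\ne b$ and any $0\le\phi\le\cL$,
\begin{equation}\label{avg}
\sum_{\bz:\ \max|h_{a'b'}|\le4\Delta}\vol(\bz)\phi(h_{ab})\ll N\Delta^{r-2}\sum_{0<|h|\le4\Delta}\phi(h).
\end{equation}

For real functions $V,W$ on $\cU$, define the sum over $4$-cycles
\[\cC(V,W)=\sum_{u_1,\dots,u_4}V(u_1)V(u_3)W(u_2)W(u_4)\,\cM_{12}\overline{\cM_{14}}\,\overline{\cM_{32}}\cM_{34},\]
where $\cM_{ab}=\cM(u_a,u_b)$. Let $W=\nu_i$, $\Delta\ge Z_i^C$, $|g'|\le1$, and $f(u)=\sum_{u'}\cM(u,u')W(u')g'(u')$. Then
\begin{equation}\label{cs}
\Big|\frac1N\sum_uV|f|^2\Big|^2\ll\fS(k)\frac\Delta N\cC(V,W),\qquad\Big(\frac1N\sum_u|f|^2\Big)^2\ll Z_i^C\frac\Delta N\cC(1,1).
\end{equation}
To see this, expand $|f|^2$ and apply Cauchy--Schwarz over the pairs $u_2,u_4$ with a common neighbour. By Proposition \ref{count}(i), \eqref{avg} and \eqref{mom}, the sum of $W(u_2)W(u_4)$ over these pairs is $O(\fS(k)N\Delta)$. By \eqref{one} and \eqref{mom}, the sum of its square is $O(Z_i^CN\Delta)$.

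We can now remove one factor of the sieve weight.

\begin{lemma}\label{dense}
Let $0\le i\le s$ and $R_i^{1/3}\le J\le\cL$. Suppose that $\Pi$ is $q_i$-coarse and $|\Pi(t,h)|\le\fb(h)\ll1/J$, where $\fb$ is supported on $0<|h|\le\Delta=D_i^6J$ and $\sum_h\fb(h)\fS(h)\ll1$. Suppose also that $\fS(k)\ll1$ and $\sum_{p\mid k,\,p>w_{i+1}}1/p\le D_i^{-30}$. Then
\[\|\Pi\|_{k,i}\ll\|\Pi\|_{k,i+1}^{1/16}+o(1).\]
\end{lemma}

\begin{proof}
Let $W\in\{\nu_i,\nu_{i+1}\}$, let $f$ be as above, and put $V=\nu_i-\nu_{i+1}$. We have $\cM\ll D_i^6/\Delta$. In $\cC(V,W)$, we estimate the cycles with a repeated vertex by \eqref{one} and \eqref{mom}. For the others we use Proposition \ref{count}(ii), H\"older's inequality and \eqref{avg}, noting that $\sum_{p\mid h,\,p>w}1/p$ has mean square $O(1/w)$. This gives
\[\frac\Delta N\cC(V,W)\ll D_i^{24}\big(Z_i^C/J+w_{i+1}^{-1/2}+D_i^{-30}\big)=o(1).\]
So by \eqref{cs},
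\begin{equation}\label{transfer}
\sum_u\nu_i|f|^2=\sum_u\nu_{i+1}|f|^2+o(N).
\end{equation}

Next we show that $\sum_u\nu_{i+1}|f|^3\ll N$. Expand this as a sum over stars with centre $u_1$ and leaves $u_2,u_3,u_4$. Stars with a repeated leaf contribute $O(NZ_i^C/J)$. By Proposition \ref{count}(i), the others contribute
\[\ll\sum_{a<b}\sum_{\bz}\fb(h_{12})\fb(h_{13})\fb(h_{14})\fS(h_{ab})\vol(\bz).\]
The terms with $a=1$ are $O(N)$, by Proposition \ref{count}(iv) and \eqref{one}. For $(a,b)=(2,3)$, the same facts let us sum out the fourth vertex. Then \eqref{triples} and \eqref{volume} bound the sum over types with given $h_{12},h_{13}$ by $O(N\fS(h_{12}))$. The remaining terms are symmetric, and the claim follows.

By Cauchy--Schwarz, \eqref{mom}, \eqref{transfer} and $\|f\|_2^2\le\|f\|_1^{1/2}\|f\|_3^{3/2}$,
\[\frac1N\sum_u\nu_i|f|\ll\Big(\frac1N\sum_u\nu_{i+1}|f|\Big)^{1/4}+o(1).\]
With $W=\nu_i$, this replaces the weight on $u$ by $\nu_{i+1}$. The same argument for the transpose of $\cM$, with $W=\nu_{i+1}$, replaces the weight on $u'$.
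\end{proof}

\begin{lemma}\label{reduce}
Let $0\le i\le s+1$, and let $v_i$ be obtained from $v_0$ by $i$ applications of Proposition \ref{major}. Let $j_0,\dots,j_{i-1}$ be independent random integers with laws $F_{J_0},\dots,F_{J_{i-1}}$, and put
\[k_\ell=1+Q_\ell j_\ell,\quad k=k_0\cdots k_{i-1},\quad K_\ell=k_{\ell+1}\cdots k_{i-1},\quad\vartheta=\sum_{\ell<i}j_\ell K_\ell\theta_\ell.\]
Suppose that $|\Pi(t,h)|\le2F_{H_i}(h)1_{h\ne0}$, and that $\Pi$ is $q_{i-1}$-coarse if $i\ge1$. If $\|\Pi(t,h)e(h\vartheta(t))\|_{k,i}$ tends to zero in probability, then $\langle v_i,\Pi\rangle=o(1)$.
\end{lemma}

\begin{proof}
We have $0<|k_\ell|\le Q_\ell J_\ell\le J_\ell^2$ and $\mathbb P(r\mid k_\ell)\le1/r+1/J_\ell$. Since $\fS(n)\ll\sum_{r\mid n}r^{-2/3}$, it follows that
\begin{equation}\label{kmom}
\E\,\fS(k_\ell)\ll1,\qquad\E\sum_{p\mid k_\ell,\ p>w}\frac1p\ll\frac1w+J_\ell^{-1/2}.
\end{equation}
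Put $\Pi_i=\Pi$ and $\Pi_\ell=\mathcal E_\ell\Pi_{\ell+1}$. Put $\vartheta_0=0$ and $\vartheta_{\ell+1}=k_\ell\vartheta_\ell+j_\ell\theta_\ell$, so that $\vartheta_i=\vartheta$. Define
\[\mathcal X_\ell=\|\Pi_\ell(t,h)e(h\vartheta_\ell(t))\|_{k_0\cdots k_{\ell-1},\,\ell}.\]
Proposition \ref{major}(ii) and \eqref{regroup} give $|\langle v_i,\Pi\rangle|\ll\mathcal X_0+o(1)$.

Let $\fb_\ell$ be twice the law of $hk_\ell\cdots k_{i-1}$, with the mass at zero removed, where $h$ is independent with law $F_{H_i}$. Then $|\Pi_\ell|\le\fb_\ell$ and $\sum\fb_\ell\fS\ll1$. By Proposition \ref{count}(i), (iv) for pairs and by \eqref{one},
\begin{equation}\label{trivial}
\mathcal X_\ell\ll\fS(k_0\cdots k_{\ell-1}).
\end{equation}
Hence $\E\mathcal X_\ell^2\ll1$, and in particular $\E\mathcal X_i=o(1)$.

For $\ell<i$ we have $\fb_\ell\le2/J_\ell$, and $\fb_\ell$ is supported on $|h|\le D_\ell^6J_\ell$. Each $J_{\ell'}$ with $\ell'<\ell$ exceeds every fixed power of $D_\ell$, and $k_{\ell'}$ has no prime factor up to $Z_{\ell'+1}$. By \eqref{kmom}, the integer $k_0\cdots k_{\ell-1}$ therefore satisfies the hypotheses of Lemma \ref{dense} with probability $1-o(1)$. When it does, that lemma and the triangle inequality give
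\[\mathcal X_\ell\ll(\E_{j_\ell}\mathcal X_{\ell+1})^{1/16}+o(1).\]
By descending induction, $\E\mathcal X_\ell=o(1)$ for every $\ell$.
\end{proof}

\subsection{The minor arc estimate}

\begin{proof}[Proof of Proposition \ref{minor}]
Write $H=H_i$, $Z=Z_i$, $Y=Y_i$ and $\Theta_h=\Gamma_h^{(i-1)}-\Gamma_h^{(i)}$. Then $\Theta_0=0$, $|\Theta_h|\le2$, and $\Theta_h$ has mean zero on each coset of $Y$. We shall prove that
\begin{equation}\label{goal}
\|F_H(h)\Theta_h(y_t)e(h\vartheta(t))\|_{k,i}^4\ll Z^CH^{-1/3}
\end{equation}
for every $0<|k|\le\cL$ and every $\vartheta$ constant on windows. The proposition then follows from Lemma \ref{reduce}. Indeed, for $i\ge1$, \eqref{freeze} shows that $\Theta_h(y_t)$ is within $2(\log N)^{-10}$ of a $q_{i-1}$-coarse function. This change is negligible against $v_i$, and also in the norm, by the bound used for \eqref{trivial}.

By Cauchy--Schwarz, \eqref{mom} and \eqref{cs}, it suffices to show that $(H/N)\cC(1,1)\ll H^{-1/3}$. By \eqref{one} there are $O(NH^3)$ cycles, of which $O(NH^2)$ have a repeated vertex. We discard the latter. By \eqref{holder}, we may replace $\Theta_h$ by a Fej\'er mean $\widetilde\Theta_h$ of degree $Z^{O(1)}$, with uniform error $1/H$. This is still bounded by $2$ and has mean zero on cosets of $Y$. Expand the four factors in Fourier series. Below, $ab$ runs over $12,14,32,34$.

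\emph{Claim.} Fix a type and frequencies $\kappa_{ab}$, all of size $Z^{O(1)}$. Suppose that the sum of
\[e\Big(\sum_{ab}\big(\kappa_{ab}\cdot y_{t_{ab}}\pm h_{ab}\vartheta(t_{ab})\big)\Big)\]
over the cycles of this type is at least $NZ^{-O(1)}$ in modulus. Then
\begin{equation}\label{relation}
h_{32}\kappa_{12}+h_{34}\kappa_{14}\in Y^\perp.
\end{equation}

To prove this, fix the top row $x$ of $\mathsf g$. It has size at most $MZ^{O(1)}$, and $m_a=x\cdot z_a$. Adding $lx$ to the bottom row changes $t_{ab}$ to $t_{ab}+lm_am_b$. The allowed $l$ form an interval of length $O(L/M)$, which splits into $\cL$ subintervals on which the four windows are fixed. For at least $M^2Z^{-O(1)}$ top rows, some subinterval has length at least $L/(M\cL)$ and carries an average of modulus at least $Z^{-O(1)}$.

Put $\lambda_{ab}^{(j)}=\kappa_{ab}\cdot c_j$. Let $j\ge1$, and suppose that $\lambda_{ab}^{(j')}$ is $(Z,j')$-major for all $j'>j$ and all $ab$. Measuring $l$ from the start of the subinterval, the coefficient of $l^j$ in the phase is
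\[\sum_{ab}(m_am_b)^j\sum_{j'\ge j}\binom{j'}j\lambda_{ab}^{(j')}t_{ab}^{j'-j}.\]
After multiplication by an integer of size $Z^{O(1)}$, the terms with $j'>j$ are within $\cL(M^2/N)^j$ of integers. Lemma \ref{weyl}(i) and the pigeonhole principle now give one integer $1\le r\le Z^{O(1)}$ with
\[\|rP_j(x)\|\le\cL(M^2/N)^j,\qquad P_j(x)=\sum_{ab}\lambda_{ab}^{(j)}(m_am_b)^j,\]
for $M^2Z^{-O(1)}$ values of $x$. The bound is at most $N^{-\varepsilon/2}$. Apply Lemma \ref{weyl}(ii) to the two coordinates of $x$ in turn, pigeonholing the multiplier in between. As $P_j$ is homogeneous of degree $2j$, all its coefficients are $(Z,j)$-major.

For $j\ge2$ the four forms $(m_am_b)^j$ are linearly independent. Indeed, a relation would read
\[m_2^j(a_{12}m_1^j+a_{32}m_3^j)=-m_4^j(a_{14}m_1^j+a_{34}m_3^j).\]
The linear forms $m_a$ are pairwise non-proportional, so the first bracket is a constant multiple of $m_4^j$. But $m_4^j$ has non-zero mixed terms in $m_1,m_3$, so both brackets vanish. By Cramer's rule, each $\lambda_{ab}^{(j)}$ is $(Z,j)$-major. Descending induction therefore takes us to $j=1$. Evaluate $P_1$ at the integer point where $m_a=h_{3a}$ for all $a$. This shows that $h_{31}(h_{32}\lambda_{12}^{(1)}+h_{34}\lambda_{14}^{(1)})$ is $(Z,1)$-major. So the vector in \eqref{relation} is $Z$-resonant, and the Claim follows from Theorem \ref{fac}(i).

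There are $Z^{O(1)}$ types and frequencies, so those violating \eqref{relation} contribute $O(1/H)$ to $(H/N)\cC(1,1)$. For a given cycle, the sum of the Fourier terms satisfying \eqref{relation} has modulus
\[\ll\Big|\int_Y\widetilde\Theta_{h_{12}}(y_{t_{12}}+h_{32}y')\,\overline{\widetilde\Theta_{h_{14}}(y_{t_{14}}+h_{34}y')}\,dy'\Big|\ll\Big(\sum_{\chi\in\widehat Y:\ h_{32}\chi\in h_{34}\widehat Y}|a_\chi|^2\Big)^{1/2}.\]
Here the $a_\chi$ are the Fourier coefficients of $y'\mapsto\widetilde\Theta_{h_{12}}(y_{t_{12}}+y')$. They depend only on $u_1,u_2$, and they satisfy $a_0=0$ and $\sum|a_\chi|^2\le4$.

If $a_\chi\ne0$, then $\chi$ is the restriction of some $\kappa$ of size $Z^{O(1)}$. By Theorem \ref{fac}(i), there is an integer vector $n$ tangent to $Y$, of size $Z^{O(1)}$, with $\kappa\cdot n\ne0$. The condition on $\chi$ forces $h_{34}\mid h_{32}\,\kappa\cdot n$, which leaves $Z^{o(1)}$ values of $h_{34}$. By \eqref{one} and Cauchy--Schwarz, the last display summed over $u_4$ is $O(H^{1/2}Z^{o(1)})$. There are $O(NH^2)$ choices of $u_1,u_2,u_3$, and the Fej\'er weights contribute at most $H^{-4}$. Thus $(H/N)\cC(1,1)\ll H^{-1/2}Z^{o(1)}$, which proves \eqref{goal}.
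\end{proof}

\subsection{The last scale}

\begin{proof}[Proof of Proposition \ref{last}]
Put $H=H_{s+1}$. The term $h=0$ contributes $O(Z_{s+1}^4/H)=o(1)$. We apply Lemma \ref{reduce} with $i=s+1$ and $\Pi=F_H(h)\widehat\sigma(h)1_{h\ne0}$. With probability $1-o(1)$ we have $\sum_{p\mid k}1/p=o(1)$. In that case \eqref{cs}, Proposition \ref{count}(iii) and \eqref{avg} give
\[\|\Pi\,e(h\vartheta)\|_{k,s+1}^4\ll\frac HN\cC(\nu_{s+1},\nu_{s+1})=\mathcal R+o(1),\]
the cycles with a repeated vertex contributing $O(Z_{s+1}^C/H)$. Here
\[\mathcal R=\frac1{NH^3}\sum_\bz c(\bz)\int_{\mathcal B(\bz)}e\Big(\sum_{\ell=0}^sj_\ell K_\ell\Phi_\ell\Big),\]
\[\Phi_\ell=h_{12}\theta_\ell(t_{12})-h_{14}\theta_\ell(t_{14})-h_{32}\theta_\ell(t_{32})+h_{34}\theta_\ell(t_{34}).\]
The sum is over types with $\max|h_{ab}|\le4H$, and $c(\bz)\ll\fS(\delta)$. The important point is that neither $c(\bz)$ nor $\Phi_\ell$ depends on $j_0,\dots,j_s$. By \eqref{avg} we always have $\mathcal R=O(1)$, so it suffices to prove that $\E\mathcal R=o(1)$.

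Put $h_*=h_{12}-h_{14}-h_{32}+h_{34}$. First consider the types with $h_*=0$. Then $h_{12},h_{32},h_{34}$ determine $h_{14}$. The identity $h_{13}h_{24}=h_{12}h_{34}-h_{14}h_{32}$ leaves $H^{o(1)}$ choices of $h_{13}$. The vector $z_4$ is determined by $z_1,z_3,h_{14},h_{34}$. By \eqref{triples} and \eqref{volume}, these types contribute
\[\ll H^{-3+o(1)}\sum_{h_{12},h_{32},h_{34}}\frac{(h_{12},h_{32})}{\max(|h_{12}|,|h_{32}|)}\ll H^{-1+o(1)}.\]

Now fix a type with $h_*\ne0$ and a point of $\mathcal B(\bz)$. It remains to show that
\begin{equation}\label{osc}
\E\,e\Big(\sum_{\ell=0}^sj_\ell K_\ell\Phi_\ell\Big)=o(1).
\end{equation}
Put $\overline K_\ell=\prod_{\ell<\ell'\le s}Q_{\ell'}J_{\ell'}$, so that $|K_\ell|\le\overline K_\ell\le D_\ell$. Let $\ell$ be the least index with $J_\ell\overline K_\ell\|\Phi_\ell\|\to\infty$. Such an index exists, because $\Phi_s=Q_sh_*\omega$ and \eqref{slow} holds.

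The terms with index greater than $\ell$ do not involve $j_\ell$. Those with smaller index change by $O(1/J_\ell)$ modulo $1$ when $j_\ell$ increases by one. By partial summation, the average over $j_\ell$ is $O(1/(J_\ell\|K_\ell\Phi_\ell\|))$. So \eqref{osc} follows if $J_\ell\|K_\ell\Phi_\ell\|\to\infty$ in probability.

Suppose not. Two independent copies of $K_\ell$ are coprime with probability $1-o(1)$, since
\[\sum_p\mathbb P(p\mid k_{\ell'})^2\ll\frac1{Z_{\ell'+1}}+\frac{\log J_{\ell'}}{J_{\ell'}}.\]
Also $|K_\ell|\ge\eta\overline K_\ell$ with probability close to $1$ when the constant $\eta$ is small. Hence there are coprime values $K,K'$ of size $\asymp\overline K_\ell$ with $\|K\Phi_\ell\|,\|K'\Phi_\ell\|\ll1/J_\ell$. B\'ezout's identity gives $\|\Phi_\ell\|\ll\overline K_\ell/J_\ell$. Since $\overline K_\ell^2=o(J_\ell)$, we deduce that
\[|K|\,\|\Phi_\ell\|=\|K\Phi_\ell\|\ll1/J_\ell,\]
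contrary to the choice of $\ell$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secmain}

We now return to ordinary limits. Besides Theorem \ref{bil}, we need an estimate for sieve weights of small level.

\begin{lemma}\label{typeI}
Let $S,U$ be as in Theorem \ref{bil}. There is $\eta=\eta(S,U)>0$ with the following property. If $\lambda=\sum_{r\le N^\eta}c_r\zeta_r$, with $r$ square-free and $|c_r|\le\tau_3(r)$, then $\E_{n\in[N]}\lambda(n)U_n(y)=o(1)$, uniformly in $y$ and the $c_r$.
\end{lemma}

\begin{proof}
By van der Corput's inequality and the unique ergodicity of $S$,
\[\limsup_{N\to\infty}\sup_y|\E_{n\in[N]}e(an/r)U_n(y)|^2\le\sigma(\{-a/r\})=0.\]
This handles each fixed $r$. Let $\lambda_H$ be the part of $\lambda$ with $H<r\le H^2$, where $2\le H\le N^\eta$. It suffices to show that $\lambda_H$ contributes $O(H^{-1/3})$, and then to sum over $H=H_*^{2^j}$ with $H_*$ large.

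By \eqref{holder}, there is a set of at most $H^{C_1}$ points $y'$, with $C_1=C_1(S,U)\geq1$, such that each sequence $(U_l(y))_{l\in[H]}$ is within $1/H$ of one of the $(U_l(y'))_{l\in[H]}$. Fix an integer $k\ge4C_1$, and put $\eta=1/(100k)$. We claim that for every scalar sequence $|\phi|\le1$,
\begin{equation}\label{moment}
\E_{x\in[N]}\big|\E_{l\in[H]}\lambda_H(x+l)\phi(l)\big|^{2k}\ll H^{-k}(\log 2H)^{O(1)}.
\end{equation}
Put $g_r(x)=\E_{l\in[H]}\zeta_r(x+l)\phi(l)$. Since $\zeta_r$ is $\mu(r)/\varphi(r)$ times a Ramanujan sum and $r>H$, Parseval's identity gives
\[\sum_{x\bmod r}|g_r(x)|^2\le\frac{r^2}{\varphi(r)^2H}.\]
Expand the power in \eqref{moment} as a sum over $r_1,\dots,r_{2k}$. With total error $O(N^{-1/2})$, we may average each term over $x$ modulo $r=\operatorname{lcm}(r_1,\dots,r_{2k})$. The average vanishes unless every prime of $r$ divides at least two of the $r_j$. In that case Cauchy--Schwarz, applied one prime at a time, bounds it by $r^{-1}H^{-k}\prod_jr_j/\varphi(r_j)$. Summing over the $r_j$ gives $H^{-k}\prod_{p\le H^2}(1+O_k(1/p))$, which proves \eqref{moment}.

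Now average over shifts $l\in[H]$ and use $U_{x+l}(y)=U_l(S^xy)U_x(y)$. Since $\E|\lambda_H|\ll(\log 2H)^{O(1)}$, the contribution of $\lambda_H$ is at most
\[\E_{x\in[N]}\max_{y'}\big|\E_{l\in[H]}\lambda_H(x+l)U_l(y')\big|+O(H^{-1/2}).\]
Applying \eqref{moment} to the matrix entries bounds this by $O(H^{-3/8}(\log 2H)^{O(1)})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that \eqref{pnt} holds. Integrating it against a $T$-invariant function shows that this function is constant, so $T$ is ergodic.

Conversely, suppose that $T$ is ergodic. Then $S$ is ergodic, and hence totally ergodic. We check that $T$ is totally ergodic. An eigenspace of $T$ is one-dimensional, so right translations by $G$ act on it by a character. If the eigenvalue is a root of unity, a power of the eigenfunction is constant. The character then has finite order, and is trivial because $G$ is connected. So the eigenfunction comes from the base and is constant.

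By the Peter--Weyl theorem, it suffices to treat $\mathbf f(y,g)=e(\kappa\cdot y)\rho(g)$, where $\rho$ is an irreducible unitary representation and $\mathbf f$ has mean zero. We have $\mathbf f(T^n(y,g))=U_n(y)\mathbf f(y,g)$ with
\[U(y)=e(\kappa\cdot(Sy-y))\rho(\psi(y)).\]
The spectral measure of $U$ is that of $\mathbf f$, and it has no rational atom by total ergodicity. We must show that $\sum_{p\le N}U_p(y)=o(N/\log N)$ uniformly in $y$.

Fix a small $\varepsilon>0$ and put $z=N^\varepsilon$. From now on, dependence of implied constants on $\varepsilon$ is indicated. Write $P^-(n)$ for the least prime factor of $n$. Take $\lambda$ from Lemma \ref{selberg}, with all primes up to $z$ and $R=N^{\eta/2}$. Then $\sum_{n\le N}\lambda(n)=(1+o(1))N$. By the fundamental lemma of the sieve \cite{FI}, the number of $n\le N$ with $P^-(n)>z$ is $NV(1+O(\varepsilon^2))$. By Lemma \ref{selberg}(ii), (iii), the other integers have total weight $O(\varepsilon^2N)$. Since $\mathcal G\asymp\varepsilon\log N$, Lemma \ref{typeI} gives
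\begin{equation}\label{rough}
\sum_{n\le N,\ P^-(n)>z}U_n(y)\ll\frac{\varepsilon N}{\log N}
\end{equation}
for large $N$.

The composite numbers in \eqref{rough} contribute
\[\sum_{z<p\le\sqrt N}\ \sum_{\substack{1<n\le N/p\\ P^-(n)\ge p}}U_{pn}(y).\]
By the upper bound sieve, the terms with $p>N^{1/2-\varepsilon}$ contribute $O(\varepsilon N/\log N)$. Split the other $p$ into dyadic ranges $(M,2M]$. The terms with $n\le\varepsilon^3N/M$ contribute $O(\varepsilon N/\log N)$ in total. Replacing $P^-(n)\ge p$ by $P^-(n)>2M$ affects only integers with two prime factors in the same range, and costs $O_\varepsilon(N/\log^2N)$ in total.

After splitting $n$ dyadically, we are left with $O_\varepsilon(\log N)$ sums, each with $ML\asymp_\varepsilon N$. By Theorem \ref{bil} with $\varepsilon/2$ in place of $\varepsilon$, each is $o(N/\log^2N)$. Hence $\sum_{p\le N}U_p(y)\ll\varepsilon N/\log N$ for large $N$, uniformly in $y$. Since $\varepsilon$ is arbitrary, the theorem follows.
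\end{proof}

\section{Proof of Theorem \ref{counter}}

Take $\alpha=\sqrt2$ and $\beta=\sqrt3$. Let $N_0$ be large, and choose integers $N_k\ge\exp(N_{k-1})$. Call a prime $p\le N_k$ \emph{isolated} if it lies in $[\sqrt{N_k},N_k-\sqrt{N_k}]$ and no other prime is within $c\log N_k$ of it. By the upper bound sieve, for a small constant $c>0$, at least nine tenths of the primes up to $N_k$ are isolated.

We define functions $f_k:\T\to[0,1]$ for $k\ge1$ inductively. By linear interpolation, choose $\phi_k:\Z\to[0,1]$ which vanishes outside $(N_{k-1},N_k)$, has increments $O(1/\log N_k)$, and satisfies
\[p\beta+\sum_{j<k}f_j(p\alpha)+\phi_k(p)\equiv k/2\pmod1\]
at the isolated primes $p\le N_k$. The arcs of radius $N_k^{-2}$ about the points $n\alpha$, $-1\le n\le N_k+1$, are disjoint. On them put $f_k(n\alpha+x)=\phi_k(n)(1-N_k^2|x|)$, and put $f_k=0$ elsewhere. Define
\[\psi(x)=\beta+\sum_{k\ge1}\big(f_k(x+\alpha)-f_k(x)\big).\]
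The $k$-th term is $O(1/\log N_k)$ and has Lipschitz constant $O(N_k^2/\log N_k)$. Therefore
\[|\psi(x+r)-\psi(x)|\ll\sum_k\frac{\min(1,rN_k^2)}{\log N_k}\ll\frac1{\log(1/r)}.\]

The support of $f_k$ has measure $O(1/N_k)$, so $\sum f_k$ converges almost everywhere. Thus $T_{\alpha,\psi}$ is measurably conjugate to the rotation by $(\alpha,\beta)$. It is ergodic, and hence uniquely ergodic by \cite{Fur}.

At an isolated prime $p\le N_k$, the second coordinate of $T_{\alpha,\psi}^p(0,0)$ is $k/2$ modulo $1$. For $f(x,y)=e(y)$, the average in \eqref{pnt} at $N=N_k$ is therefore within $1/5$ of $(-1)^k$. So the limit does not exist. \qed

\appendix
\section{Proof of Proposition \ref{count}}\label{app}

We first reduce the sum to local averages, and then estimate those averages.

Configurations of type $\bz$ correspond to integer matrices $\mathsf g$ of determinant $k$ with primitive top row $x$, such that each $\mathsf gz_a$ lies in $(M,2M]\times(L,2L]$ and the coprimality conditions hold. These conditions involve only $x$ modulo the primes dividing $k\delta$. Put $\xi=n_1/m_1$. For fixed $x$, the bottom row runs through a coset of $\Z x$, and $\xi$ runs through a coset of $\Z$. Moreover
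\[n_a=\xi m_a+kh_{1a}/m_1,\qquad t_{ab}=\xi m_am_b+O(\cL).\]

Divide $(x,\xi)$-space into cubes of side $P=\lfloor N^{\varepsilon/2}\rfloor$. Since $M$ and $L/M$ are at least $N^\varepsilon$, the quantities $m_a,n_a,t_{ab}$ have relative variation at most $\cL N^{-\varepsilon/2}$ on each relevant cube. So the cubes on which one of them comes near an end of its range, or of a window, have total volume at most $\cL N^{1-\varepsilon/2}$. The weights are $N^{o(1)}$ by Lemma \ref{selberg}(ii), so these cubes can be discarded.

Let $\mathsf g^*$ be a uniformly random matrix over $\prod_p\Z_p$ with determinant $k$ and unimodular top row. Its components at different primes are independent. In a cube, the number of $\mathsf g$ in a given class modulo $r$ is
\[\frac6{\pi^2}P^3\,\mathbb P(\mathsf g^*\text{ lies in the class})+O(P^2N^{o(1)}).\]
This follows by M\"obius inversion for the primitive top row, since adding multiples of $x$ runs periodically through all possible bottom rows modulo $r$.

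By Lemma \ref{selberg}(i), each weight is a sum of terms $c_r\zeta_r$ with $r\le w_0^7$, where $c_1=1$ and $|c_r|\le\tau_3(r)$. There are at most eight coordinates $m_a,n_a$. We thus get at most $w_0^{56}$ monomials, each of period at most $\cL w_0^{56}$ once the other congruence conditions are included. Summing over monomials and classes gives a relative error at most $w_0^{280}N^{o(1)}/P$. Hence
\begin{equation}\label{local}
\Sigma=\int_{\mathcal B(\bz)}\E\Big(1_{\rm cop}\,\Psi\prod_aW_a(\mathsf g^*z_a)\Big)+O(N^{1-\varepsilon/5}),
\end{equation}
where $1_{\rm cop}$ encodes the coprimality conditions. In $\Psi$, the windows are read from $(x,\xi)$ and the residues modulo $q$ from $\mathsf g^*$. The same argument with $k=1$ and no weights gives (iv).

Now fix a prime $p$, and consider the product of $\zeta_p$ over a non-empty set of the coordinates $m_a,n_a$. Each coordinate vanishes modulo $p$ with probability $O(1/p)$. So the mean of the absolute value of this product is $O(1/p)$.

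If $p\nmid k\delta$, the mean of the product itself is $O(1/p^2)$. Indeed, each coordinate then vanishes with probability $1/(p+1)$, so a single factor has mean $1/(p^2-1)$. Two distinct coordinates vanish together with probability $O(1/p^2)$. Since $\zeta_p=1/(p-1)$ away from zero, products of two or more factors have mean $O(1/p^2)$ as well.

Put $\epsilon_p=C/p$ if $p\mid k\delta$, and $\epsilon_p=C/p^2$ otherwise. By independence, the monomials involving exactly a given set of primes contribute at most the product of $\epsilon_p$ over that set. This remains true with the factor $1_{\rm cop}$.

For (i), the weights are non-negative, so we may replace $\Psi$ by $1$. The expectation in \eqref{local} is then at most $\prod_p(1+\epsilon_p)\ll\fS(k\delta)$.

For (ii), factor each weight into its parts from primes up to $w_{i+1}$ and above $w_{i+1}$. The first parts are non-negative, and $\Psi$ depends only on those primes. Their contribution is $O(\fS(k\delta))$, as in (i). In the expansion of the second parts the constant monomial is absent, because $W_1=\nu_i-\nu_{i+1}$. Their contribution is therefore $O\big(\prod_{p>w_{i+1}}(1+\epsilon_p)-1\big)$, which gives (ii).

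For (iii), $\Psi$ comes out of the expectation. Let $\mathfrak s(\bz)$ be the remaining expectation when $k=1$. At a prime $p\nmid k$, multiplying the bottom row by $k^{-1}$ shows that all local means are the same as for $k=1$. At a prime $p\mid k$, they change by $O(1/p)$. Changing one prime at a time gives (iii). \qed

\begin{thebibliography}{99}
\bibitem{Bou} J. Bourgain, \emph{On the correlation of the Moebius function with rank-one systems}, J. Anal. Math. 120 (2013).
\bibitem{CFZ} D. Conlon, J. Fox and Y. Zhao, \emph{A relative Szemer\'edi theorem}, Geom. Funct. Anal. 25 (2015).
\bibitem{Fav} A. de Faveri, \emph{M\"obius disjointness for $C^{1+\varepsilon}$ skew products}, arXiv:2002.01076.
\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc., 2010.
\bibitem{Fur} H. Furstenberg, \emph{Strict ergodicity and transformation of the torus}, Amer. J. Math. 83 (1961).
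\bibitem{GT3} B. Green and T. Tao, \emph{Restriction theory of the Selberg sieve, with applications}, J. Th\'eor. Nombres Bordeaux 18 (2006).
\bibitem{GT2} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012).
\bibitem{GT} B. Green and T. Tao, \emph{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. 175 (2012).
\bibitem{HWY} W. Huang, Z. Wang and X. Ye, \emph{Measure complexity and M\"obius disjointness}, Adv. Math. 347 (2019).
\bibitem{Hug} S. D. Hughes, \emph{Two-point Chowla and multiplicative functions at shifted primes}, arXiv:2612.15815.
\bibitem{Kan} A. Kanigowski, \emph{Prime orbits for some smooth flows on $\T^2$}, arXiv:2005.09403.
\bibitem{KLR1} A. Kanigowski, M. Lema\'nczyk and M. Radziwi{\l}{\l}, \emph{Rigidity in dynamics and M\"obius disjointness}, arXiv:1905.13256.
\bibitem{KLR2} A. Kanigowski, M. Lema\'nczyk and M. Radziwi{\l}{\l}, \emph{Prime number theorem for analytic skew products}, Ann. of Math. 199 (2024); arXiv:2004.01125.
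\bibitem{Lic} J. D. Lichtman, \emph{Improved bounds for the binary Chowla conjecture}, arXiv:2611.28392.
\bibitem{LS} J. Liu and P. Sarnak, \emph{The M\"obius function and distal flows}, Duke Math. J. 164 (2015).
\bibitem{MR} C. Mauduit and J. Rivat, \emph{Sur un probl\`eme de Gelfond: la somme des chiffres des nombres premiers}, Ann. of Math. 171 (2010).
\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{On the distribution of reduced residues}, Ann. of Math. 123 (1986).
\bibitem{Mul} C. M\"ullner, \emph{Automatic sequences fulfill the Sarnak conjecture}, Duke Math. J. 166 (2017).
\bibitem{OAI} OpenAI, \emph{The Poisson--Dirichlet law for prime predecessors}, preprint, 2026, github.com/openai/math.
\bibitem{Sar} P. Sarnak, \emph{Three lectures on the M\"obius function, randomness and dynamics}, Institute for Advanced Study lecture notes.
\bibitem{Wang} Z. Wang, \emph{M\"obius disjointness for analytic skew products}, Invent. Math. 209 (2017).
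\bibitem{Wei} F. Wei, \emph{M\"obius disjointness for product flows of rigid dynamical systems and affine linear flows}, arXiv:2101.10134.
\end{thebibliography}
\end{document}
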